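# Two-Player Repeated Games with Deterministic Public Signals Are Undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Repeated games are the basic model of long-term interaction. When the players see each other's actions, the folk theorem describes the equilibrium payoffs by finitely many linear inequalities. When they see only a signal, a comparable description has been sought since Lehrer's work around 1990. We show that no effective description exists, even with *two players, no chance moves, and a single signal seen by both*. It is undecidable whether a given vector is a uniform Nash equilibrium payoff of such a game, and no algorithm approximates the set of these payoffs. The result is related to the discovery of Gutierrez, Harrenstein, Perelli, and Wooldridge that splitting a state into bisimilar copies can change a game's equilibria. We show that splitting the only state of a one-state system suffices to encode the halting problem.

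## 1. Introduction

The *folk theorem* is a cornerstone of the theory of repeated games. If actions are observed, the long-run equilibrium payoffs are exactly the feasible payoffs that give every player at least her minmax value [AS94]. For two players they form a polygon that can be computed by linear programming.

Often, however, a player sees only a signal produced by the joint action. Lehrer characterised the equilibrium payoffs for several signalling structures [Leh90, Leh92b], and for two players with a correlation device [Leh92a]. Characterisations are also known for pure strategies with public signals [Tom98] and for players with a mediator [RT04]. For ordinary Nash equilibrium the problem has remained open, even with two players; see the survey [RT11]. We consider its most restricted natural form:

> *Can the Nash equilibrium payoffs of a two-player repeated game with deterministic public signals be computed from the game?*

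We show that they cannot, even approximately. This also rules out every effective formula built from finitely many bounded variables and non-strict polynomial or entropy inequalities.

Our setting has a counterpart in concurrency theory. Gutierrez, Harrenstein, Perelli, and Wooldridge [GHPW19] distinguish *computation-based* strategies, which read past actions, from *run-based* strategies, which read past states. They show that equilibria of the second kind are not invariant under bisimilarity. The choice of which actions lead to which copy of a state determines which deviations can be told apart, and hence which can be punished.

A public signalling structure is exactly such a choice, made for a system bisimilar to a single state. We use it as a programming device. The deviations that we leave invisible force any efficient equilibrium to describe a finite graph with prescribed local properties. Whether such graphs exist is undecidable, by work of Bowen, Chapman, Lubotzky, and Vidick [BCLV24, BCV25].

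The absence of chance and of private signals is the main obstacle. Every random bit and every secret must be produced by the players, who may prefer to cheat together. Moreover, the randomness that hides a message in a public signal can itself carry a message in the opposite direction. Sections 3 and 4 give the game and its intended equilibrium. Sections 5 and 6 show that cheating does not help, and Section 7 draws the conclusions.

### 1.1. A Motivating Example

Suppose that player 1 chooses a random *packet* $X\in\mathbb Z_q$, while player 2 chooses a sign $J$ and a random *pad* $y\in\mathbb Z_q$. The next state is $y+X$ if $J=1$, and $y$ otherwise. Although the state is public, player 2 learns $X$ precisely when $J=1$, and player 1 does not learn whether he has.

Now take two packets $X,X'$ with signs $J,J'$. Let player 1 later publish $X+X'$, and later still $X$. Player 2 can predict the first value if he received *both* packets, and the second if he received *at least one*. Changing a single sign changes his ability to predict exactly one of the two values.

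Could the players instead arrange that the second value is predictable when $J=1$ or $J''=1$, for some third packet $X''$? If $J'=1$ and $J''=-1$, the packet $X$ alone would then unlock two independent secrets, each as long as itself. This is impossible. The players must therefore use *the same pairing on both occasions*, although the game has no memory. Such pairings will be the edges of our graph.

## 2. Preliminaries

### Games and Bisimilarity

A *game* $G$ consists of finite action sets $\mathrm{Ac}_1,\mathrm{Ac}_2$, a finite set of states $\mathrm{St}$, a map $\mathrm{tr}\colon \mathrm{Ac}_1\times\mathrm{Ac}_2\to\mathrm{St}$, and payoff functions $g_1,g_2\colon \mathrm{Ac}_1\times\mathrm{Ac}_2\to\mathbb Q$. In each round the players act simultaneously, and then both see the state assigned to their actions by $\mathrm{tr}$. They do not see their payoffs.

This is a deterministic concurrent game structure whose transitions ignore the current state. If all states carry the same label, they are all bisimilar.

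### Strategies and Equilibria

A *strategy* is a probability distribution over run-based strategies, that is, over maps from finite state sequences to actions. Equivalently, by Kuhn's theorem, it chooses a random action given the past states and the player's own past actions.

Write $\gamma_i^T(\sigma)$ for player $i$'s expected average payoff over $T$ rounds under the profile $\sigma$. This profile is an *$\varepsilon$-equilibrium of the $T$-round game* if neither player $i$ can raise $\gamma_i^T$ by more than $\varepsilon$ by deviating.

It is a *uniform equilibrium* if $\gamma^T(\sigma)$ converges and, for each $\varepsilon>0$, it is an $\varepsilon$-equilibrium for all large $T$. The set of limit payoffs of uniform equilibria is $E(G)$.

### Entropy

Logarithms are binary. We use the chain rule and the following standard facts [CT06].

- **(E1)** If a variable has at most $N$ values and its likeliest value has probability $1/N+z$, then its entropy is at least $-\log(1/N+z)\ge\log N-2Nz$.
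- **(E2)** (Fano.) If $U$ has at most $N$ values and can be guessed from $V$ with error probability $z$, then $H(U\mid V)\le H_2(z)+z\log N$. Here $H_2(z)\le\min(1,2\sqrt z)$ is the binary entropy.
- **(E3)** (Pinsker.) The expected total variation distance between the laws of $U$ given $(V,W)$ and given $W$ is at most $\sqrt{I(U;V\mid W)}$. If $U$ has $N$ values, the expected distance of its law given $V$ from the uniform law is at most $\sqrt{\log N-H(U\mid V)}$.

### Boolean Functions

For $f\colon\{\pm1\}^d\to\{\pm1\}$, let $W_0,W_1,W_{\ge2}$ be the sums of its squared Fourier coefficients of degree $0$, $1$, and at least $2$. These add up to $1$.

Let $J$ be uniform, and obtain $J'$ by flipping each coordinate independently with probability $\eta\le1/2$. The usual formula for noise sensitivity [O'D14] gives
$$\Pr[f(J)\ne f(J')]\ \ge\ \eta\,(W_1+2W_{\ge2})-2\eta^2. \tag{1}$$

A *literal* is a function $\pm J_u$. The theorem of Friedgut, Kalai, and Naor [FKN02] states that $f$ differs from some literal with probability at most $\kappa(1-W_1)$, where $\kappa$ is an absolute constant.

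### Graph Tests

A *graph test* consists of a finite set $\Sigma$ of colours, a finite nonempty set $L\subseteq\Sigma^*$ of words of even length, and a family $\mathcal D$ of subsets of $L$.

A *graph* has two disjoint sides $V_0,V_1$ of equal finite nonzero size, and a perfect matching between them for each colour. Write $v\cdot w$ for the vertex reached from $v$ by following the colours of $w$. The *pattern* of $v$ is $\{w\in L: v\cdot w=v\}$. The *value* of the graph is the fraction of vertices of $V_0$ whose pattern lies in $\mathcal D$.

**Theorem 2.1** ([BCLV24, BCV25]). *From a Turing machine one can compute a graph test and a rational $\lambda>0$ with the following properties. If the machine halts, some graph has value $1$. Otherwise every graph has value at most $1-\lambda$.*

The cited papers prove this for *subgroup tests*, by composing the reduction of [BCLV24] with the main theorem of [BCV25]. There a free group acts on a finite set, and a challenge drawn from a finite list inspects which of finitely many group elements fix a uniformly random point.

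To obtain our form, require all challenges of positive probability to be passed at once. This preserves value $1$ and raises no value. Then add a colour $*$, and replace each generator $s$ by the word $s*$ and its inverse by $*s$. Every graph induces an action on $V_0$, and every finite action arises in this way.

## 3. Games from Graph Tests

Fix a graph test and an integer $q\ge2$. We define a game $G_q$.

### Positions and Slots

We use a forest with two components.

- The *tree* has as vertices the prefixes of words in $L$, including the empty word $e$. An edge of colour $s$ joins $w$ to $ws$.
- The *star* has a centre $o$, joined to a leaf $o_s$ for each $s\in\Sigma$.

The vertices of the forest are called *positions*, and they form a set $P$ of size $n$. Let $P_0$ consist of $o$ and the words of even length, and let $P_1=P\setminus P_0$. Number the tree edges $1,\dots,m$. Edge $k$ has colour $s_k$ and endpoints $p_k\in P_0$ and $p'_k\in P_1$.

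There is one *slot* for each position, and there are two *gate* slots $\wedge_k,\vee_k$ for each $k\le m$. Choose a bijection $\iota\colon P\to\{0,\dots,n-1\}$, and give the slots the lengths
$$c_{\wedge_k}=c_{\vee_k}=2^k,\qquad c_p=2^{m+2}\big((n+1)^n+(n+1)^{\iota(p)}\big).$$
Put $\Gamma=\sum_{k=1}^m2^k$ and $\beta_i=\Gamma+\sum_{p\in P_i}c_p$. The total length of the slots is $C=\beta_0+\beta_1$.

**Lemma 3.1.** *If nonnegative integers $j_p$ satisfy $\sum_pj_pc_p=\beta_i-\Gamma$, then $j_p=1$ for $p\in P_i$, and $j_p=0$ otherwise.*

*Proof.* After division by $2^{m+2}$, the right side is less than $(|P_i|+1)(n+1)^n$. Hence $\sum_p j_p\le n$, and we may compare digits in base $n+1$. ∎

A *report* is a vector $x\in\{\pm1\}^P$. It gives each slot a sign:
$$z_p(x)=x_p,\qquad z_{\wedge_k}(x)=\min(x_o,x_{o_{s_k}}),\qquad z_{\vee_k}(x)=\max(x_{p_k},x_{p'_k}).$$
A slot is *open* if its sign is $1$, and *closed* otherwise. Let $h(x)$ be the total length of the closed slots.

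The set $\Phi$ of *bets* consists of the following functions of $x$:

- the zero function;
- $\pm x_p$ for each position $p$, and $\pm x_px_{p'}$ for each edge $\{p,p'\}$ of the forest;
- $-x_ex_w$ for each $w\in L$;
- for each $Q\subseteq L$ with $Q\notin\mathcal D$, the function
$$\varphi_Q(x)=1-\sum_{w\in Q}(1-x_ex_w)-\sum_{w\in L\setminus Q}x_ex_w.$$

Every bet is at most $2n+1$ in absolute value.

### Actions and States

An action has two parts: a *move*, which affects the state, and wagers, which do not.

A move $(K,X,r,\ell)$ of player 1 consists of:

- *keys* $K\in\mathbb Z_q^C$, one for each slot, of that slot's length;
- two *packets* $X=(X_0,X_1)\in\mathbb Z_q^{\beta_0}\times\mathbb Z_q^{\beta_1}$;
- a *pad* $r\in\{\pm1\}^{n+2}$;
- a flag $\ell\in\{0,1\}$, where $\ell=1$ means that she *looks*.

A move $(J,x,y)$ of player 2 consists of signs $J=(J_0,J_1)\in\{\pm1\}^2$, a report $x$, and a pad $y\in\mathbb Z_q^C$. He *receives* packet $i$ if $J_i=1$. Let $X^J$ be $X$ with the unreceived packets replaced by zeros, and let $\beta(J)$ be the total length received.

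The next state is $(K,R,Y)$, where
$$R=\begin{cases}r&\text{if }\ell=0,\\ r\cdot(J,x)&\text{if }\ell=1,\end{cases}\qquad\quad Y=y+X^J,$$
and the product is coordinatewise. Thus player 2 learns the packets he receives, and player 1 learns $(J,x)$ when she looks.

### Payoffs

Player 1's wagers are a bet $\varphi\in\Phi$ and a *table* $\psi$, which maps each report to a guess of $(J,Y)$. She wins
$$a=\varphi(x)+q^{C+1}\Big(\mathbf 1[\psi(x)=(J,Y)]-\frac1{4q^C}\Big).$$

Player 2's wager is a *forecast* of the next state. Let $K^+$ and $K^-$ be the keys of the open and closed slots. Put $F=1$ if his forecast of $K^+$ is wrong, and $F=0$ otherwise. Given his move, the triple $(K^-,R,Y)$ has $\nu=2^{n+2}q^{h(x)+\beta(J)}$ possible values. He wins
$$b=\mathbf 1[\text{his forecast of }(K^-,R,Y)\text{ is right}]-1/\nu .$$

Finally, let $\tau=\sum_px_p-|P_0|J_0-|P_1|J_1$, and put $D_1=n(n+2)(2n+1)$ and $D_2=4n+2$. The payoffs are
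$$g_1=a-2b-\tau-D_1\ell,\qquad g_2=b-2a+\tau-D_2F.$$
In particular,
$$g_1+g_2=-a-b-D_1\ell-D_2F. \tag{2}$$

A *token* is a pair $u=(t,i)$ of a round and a *side* $i\in\{0,1\}$. Its packet, sign, and length are written $X_u$, $J_u$, and $\beta_u=\beta_i$.

## 4. From Graphs to Equilibria

We first turn the motivating example into an equilibrium.

**Lemma 4.1.** *If some graph has value $1$, then $(0,0)\in E(G_q)$.*

*Proof.* Let the graph have $N$ vertices on each side, and divide time into blocks $0,1,2,\dots$ of $N$ rounds. Within each block, label the rounds by $V_0$ and the tokens of side $i$ by $V_i$. In round $v$ of block $j$, assign tokens to positions as follows:

- $o$ and $o_s$ get the tokens $v$ and $v\cdot s$ of block $j-1$;
- a word $w$ gets the token $v\cdot w$ of block $j-2$.

For a fixed position, this is a bijection from the rounds of block $j$ to the tokens of that position's side in the earlier block. From block $2$ on, define the *true report* by $x_p^*=J_u$, where $u$ is the token assigned to $p$.

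*The strategies.* Cut each packet of side $i$ into a $p$-piece of length $c_p$ for each $p\in P_i$, and a $k$-piece of length $2^k$ for each $k\le m$. Player 1 draws her packets, pad, and table uniformly, bets $0$, and never looks. Her keys are:

- for slot $p$, the $p$-piece of the token at $p$;
- for slot $\wedge_k$, the sum of the $k$-pieces of the tokens at $o$ and $o_{s_k}$;
- for slot $\vee_k$, the $k$-piece of the token at $p_k$.

Keys that refer to a nonexistent block are zero.

We claim that from block $2$ on, whatever player 2 does, his information determines the keys that are open under $x^*$, and leaves the other keys independent and uniform.

To see this, group the pieces into *units*. A unit is either one $p$-piece, or the pair of $k$-pieces of two tokens of the same block that are matched in colour $s_k$. Each observation he makes of the pieces concerns a single unit. So, given his information, the units are independent, and each is uniform subject to those observations. Distinct slots of a round use distinct units.

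A $p$-piece is used only once, and until then he knows it if he received it and it is uniform otherwise. A pair is used twice. First its sum is the key of $\wedge_k$, which he knows if he received both pieces and which is otherwise uniform. In the next block its two tokens occupy $p_k$ and $p'_k$ together, and one piece is the key of $\vee_k$. As the sum is now public, he knows this key if he received either piece, and it is otherwise uniform. This proves the claim.

Player 2 draws $J$ and $y$ uniformly. He reports all $-1$ in the first two blocks, and $x^*$ afterwards. He forecasts $K^+$ by the decoding just described, and $(K^-,R,Y)$ uniformly among its $\nu$ possible values. From block $2$ on, both expected payoffs are zero.

*Deviations by player 1.* Whatever she does, $b$ has mean zero, and so does $\tau$ from block $2$ on. Her table also has mean zero, since $(J,Y)$ is uniform given her information, her action, and $x$.

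She learns about signs only by looking. A look reveals at most $n+2$ signs, and each sign occurs in at most $n$ reports. Hence her bets in rounds whose report uses an already revealed sign earn at most $D_1$ per look, which is what a look costs.

In any other round $v$ from block $2$ on, the signs in the report are fair and independent for distinct tokens, given her information. Then $\mathbb E x_p=0$, and $\mathbb E x_px_{p'}=0$ on edges. Also $\mathbb E x_ex_w$ is $1$ if $w$ lies in the pattern $Q_v$ of $v$, and $0$ otherwise. As $Q_v\in\mathcal D$, we get $\mathbb E\varphi_Q=1-|Q\triangle Q_v|\le0$. So no bet has positive mean, and her expected total payoff is bounded above independently of $T$.

*Deviations by player 2.* Whatever he does, $a$ has mean zero. From block $2$ on, given his information and action,
$$\mathbb E\Big[b+\sum_px_p-D_2F\Big]\le\sum_px_p^*.$$
There are three cases.

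- If $x=x^*$, then $\mathbb Eb\le0$ by the claim.
- If $x\le x^*$ and $x\ne x^*$, then the sum falls by at least $2$, while $b\le1$.
- If $x_p>x^*_p$ for some $p$, then $F=1$ with probability at least $1/2$, while the other terms gain at most $2n+1$.

Summed over $T$ rounds, the terms $\sum_px^*_p$ cancel the terms $|P_0|J_0+|P_1|J_1$, except in a bounded number of blocks. So his expected total payoff is also bounded above independently of $T$. ∎

## 5. Properties of Efficient Equilibria

Throughout this section we fix $T\ge1$, a number $\delta\in(0,1)$, and a $\delta$-equilibrium $\sigma$ of the $T$-round game with
$$\gamma_1^T(\sigma)+\gamma^T_2(\sigma)\ge-\delta.$$

We write $\langle Z_t\rangle$ for $\frac1T\sum_{t\le T}\mathbb EZ_t$. The constants in $O(\cdot)$ are computable from the test and **do not depend on $q$**. We write $o(1)$ for a term of size at most $M\delta^{c}$, where $M,c>0$ are computable from the test and $q$. None of these bounds depends on $T$ or $\sigma$.

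Let $m^1_t,m^2_t$ be the moves in round $t$. The *records* $\mathcal A_t$ and $\mathcal B_t$ consist of the states produced before round $t$, together with the earlier moves of player 1 and player 2, respectively.

**Lemma 5.1.** *Given $\mathcal A_t$, the move $m_t^1$ is independent of player 2's actions in rounds $1,\dots,t$. Given $\mathcal B_t$, player 2's action in round $t$ is independent of $m^1_1,\dots,m^1_t$.*

*Proof.* The probability of a play is a product of two factors, each depending only on the states and on one player's actions. Wagers do not affect states, so summing over a player's wagers preserves this form. Both statements follow. ∎

### Invisible Deviations

A player can change her wagers and carry on as if she had not. The states are unchanged, so the opponent cannot react.

**Lemma 5.2.** *We have $\langle a_t\rangle\le2\delta$ and $\langle\ell_t\rangle,\langle F_t\rangle=o(1)$. Moreover:*

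1. *$\langle\alpha_t\rangle=o(1)$, where $\alpha_t=\max_{\varphi\in\Phi}\mathbb E[\varphi(x_t)\mid\mathcal A_t]$;*
2. *$\langle\log\nu_t\rangle\ge n+2+C\log q-o(1)$;*
3. *$\langle H(K^-_t,R_t,Y_t\mid\mathcal B_t,m_t^2)\rangle\ge\langle\log\nu_t\rangle-o(1)$.*

*Proof.* Let $a^*$ be player 1's average winnings if she chooses her wagers optimally given her record and move. Define $b^*$ likewise for player 2, who leaves his forecast of $K^+$ unchanged. The optimal bet, table, and forecast each have nonnegative expected winnings.

The equilibrium condition gives $a^*\le\langle a_t\rangle+\delta$ and $b^*\le\langle b_t\rangle+\delta$. By (2), it follows that $\langle a_t\rangle\le2\delta$ and
$$a^*+b^*+\langle\ell_t\rangle+\langle F_t\rangle\le3\delta.$$
This gives part 1, and part 3 follows by (E1).

For part 2, note that $h(x)-C/2$ is a linear combination of the functions $x_p$ and the edge products $x_px_{p'}$. So $\langle h(x_t)\rangle\ge C/2-o(1)$ by part 1. Since constant tables win $o(1)$, the law of $(J_t,Y_t)$ is on average $o(1)$-close to uniform. Hence also $\langle\beta(J_t)\rangle\ge C/2-o(1)$. ∎

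### Free Rounds

Looking need not be invisible, because it changes $R$. If player 1 were committed to her pad, even through a checksum hidden in earlier packets, player 2 could catch her. The next lemma shows that the keys leave no room for such commitments.

**Lemma 5.3.** $\langle H(r_t\mid\mathcal A_t,K_t,X_t,\ell_t)\rangle\ge n+2-o(1)$.

*Proof.* If $\alpha_t\le1/6$, then given $\mathcal A_t$ each slot is open with probability at least $1/4-3\alpha_t/4\ge1/8$. By Lemma 5.1, player 2's report and forecast are independent of $K_t$ given $\mathcal A_t$. For each slot $i$ we then have
$$\Pr[F_t=1\mid\mathcal A_t]\ge\tfrac18\big(1-\max_z\Pr[K_{t,i}=z\mid\mathcal A_t]\big).$$
Thus $K_t$ can be guessed from $\mathcal A_t$ with average error probability $o(1)$. By (E2), $\langle H(K_t\mid\mathcal A_t)\rangle=o(1)$. Similarly $\langle H(\ell_t)\rangle=o(1)$.

The chain rule and Lemma 5.1 give
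$$H(\mathcal A_{T+1},\mathcal B_{T+1})=\sum_t\big[H(m^1_t\mid\mathcal A_t)+H(m^2_t\mid\mathcal B_t)\big],$$
$$H(\mathcal B_{T+1})=\sum_t\big[H(m^2_t\mid\mathcal B_t)+H(K_t,R_t,Y_t\mid\mathcal B_t,m^2_t)\big].$$
The first quantity is at least the second. So Lemma 5.2 yields
$$\langle H(m^1_t\mid\mathcal A_t)\rangle\ge n+2+C\log q-o(1).$$
The keys and flag contribute $o(1)$ to this entropy, and the packets contribute at most $C\log q$. The rest comes from the pad. ∎

We now describe player 1's behaviour in a different way, without changing the law of the moves. She first draws $(K_t,X_t,\ell_t)$ from its law given her record. Let $\mu$ be the conditional law of her pad.

If $\ell_t=0$, then with probability $2^{n+2}\min_r\mu(r)$ she declares the round *free* and draws the pad uniformly. Otherwise she draws it from the normalised remainder of $\mu$. If $\ell_t=1$, she draws it from $\mu$ and the round is not free. By Lemma 5.3 and (E3), the expected fraction of rounds that are not free is $o(1)$.

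From now on her moves and records include these declarations. They use only her own randomisation, so Lemma 5.1 still holds. Put
$$\mathcal A_t^+=(\mathcal A_t,m^1_t),\qquad\omega=\mathcal A_{T+1}.$$
Let $V_t=(J_t,x_t)$ if round $t$ is free, and let $V_t$ be blank otherwise.

**Lemma 5.4.** *Mark each round independently with probability $\eta$. Suppose that player 1 chooses her wagers in round $t$ knowing the marks, $\mathcal A^+_t$, and $V_s$ for all marked $s<t$. Then the best bet and the best table each win at most $D_1\eta+3\delta$ on average.*

*Proof.* Consider the following deviation. In each free marked round she looks, using a uniform pad. She then continues as if she had not looked and her pad had been $R_t$.

In a free round, $R_t$ is uniform and independent of the past, of $(K_t,X_t)$, and of player 2's action, whether or not she looks. So her simulated moves, the states, and his actions have exactly their original joint law. In particular the means of $b_t$ and $\tau_t$ are unchanged.

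She now has the stated information, apart from the current simulated pad in a free round, which is irrelevant by the same independence. The extra looks cost at most $D_1\eta$ per round. So her optimal winnings are at most $\langle a_t\rangle+\delta+D_1\eta$. Both parts of these winnings are nonnegative. ∎

### What Player 1 Learns

Player 2 controls $Y$ and could use it to send messages. We show that player 1 nevertheless knows little about his signs and reports, even at the end of the game. Below, $J$ and $x$ denote the whole sequences of signs and reports.

**Lemma 5.5.** *We have*

1. *$H(J\mid\omega)\ge(2-O(1/q)-o(1))\,T$;*
2. *$\big\langle\max_{\varphi\in\Phi}\mathbb E[\varphi(x_t)\mid\omega]\big\rangle\le O(q^{-1/4})+o(1)$.*

*Proof.* Put
$$\Delta_t=2+C\log q-H(J_t,Y_t\mid\mathcal A^+_t,V_{<t},x_t).$$
Apply Lemma 5.4 to tables, with $\eta=1$. The stake is $q^{C+1}$, so (E1) gives $\langle\Delta_t\rangle\le8(D_1+3)/q$.

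Unless $\ell_t=1$, the value $R_t$ is determined by $\mathcal A_t^+$. Therefore
$$\Lambda:=\sum_tI(R_t,Y_t;V_{\le t}\mid\mathcal A^+_t)\le\sum_t\big(\Delta_t+(n+2)\mathbb E\ell_t\big)=(O(1/q)+o(1))\,T.$$

Let each $Z_t$ be a function of $V_t$. Expand $H(\omega,Z)$ and $H(\omega)$ chronologically, in the order $m_t^1,Z_t,(R_t,Y_t)$. The terms for the moves agree by Lemma 5.1. Subtracting gives
$$\sum_tH(Z_t\mid\mathcal A_t^+,Z_{<t})-H(Z\mid\omega)=\sum_tI(R_t,Y_t;Z_{\le t}\mid\mathcal A^+_t)\le\Lambda. \tag{3}$$

For part 1, let $Z_t$ be $J_t$ in free rounds and blank otherwise. Then
$$H(Z_t\mid\mathcal A^+_t,Z_{<t})\ge2-\Delta_t-2\Pr[t\text{ is not free}].$$
Since $H(J\mid\omega)\ge H(Z\mid\omega)$, the claim follows from (3).

For part 2, mark rounds with probability $\eta=q^{-1/2}$. Let $Z_t$ be $V_t$ in marked rounds and blank otherwise. Let $\mathcal H_t$ consist of the marks, $\mathcal A_t^+$, and $Z_{<t}$. Apply (3) for each fixed marking and average. As the mark of round $t$ is independent of everything else, we obtain
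$$\eta\sum_tI(V_t;\omega\mid\mathcal H_t)=\sum_tI(Z_t;\omega\mid\mathcal H_t)\le\Lambda.$$
Allowing for the rounds that are not free,
$$\langle I(x_t;\omega\mid\mathcal H_t)\rangle\le O(q^{-1/2})+o(1).$$

By Lemma 5.4, the best bet given $\mathcal H_t$ wins $O(\eta)+o(1)$ on average. By (E3), the best bet given $(\mathcal H_t,\omega)$ wins at most $O(q^{-1/4})+o(1)$ more. The best bet given $\omega$ alone does no better. ∎

### A Contraction Inequality

For sequences of signs and of reports, define
$$d_{\rm in}(J,J')=\sum_{u:\,J_u\ne J'_u}\beta_u,\qquad d_{\rm out}(x,x')=\sum_t\ \sum_{i:\,z_i(x_t)\ne z_i(x'_t)}c_i.$$
The next lemma says that a packet cannot unlock keys longer than itself.

**Lemma 5.6.** *On any extension of the probability space, let $(\omega,J',x')$ have the same law as $(\omega,J,x)$. Then*
$$\mathbb E\,d_{\rm out}(x,x')\le\mathbb E\,d_{\rm in}(J,J')+(O(1/\log q)+o(1))\,T.$$

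*Proof.* Given $m_t^2$, the pair $(R_t,Y_t)$ has at most $2^{n+2}q^{\beta(J_t)}$ values. So Lemma 5.2(3) gives
$$\langle H(K_t\mid\mathcal B_t)\rangle\ge\langle h(x_t)\rangle\log q-o(1). \tag{4}$$
Player 2's action is independent of $K_t$ given $\mathcal B_t$. So (E2) gives
$$\langle H(K^+_t\mid\mathcal B_t,x_t)\rangle=o(1). \tag{5}$$

The record $\mathcal B_t$ is equivalent to the earlier states, signs, reports, and received packets. It is therefore a function of $(\omega,J,x)$. Let $\mathcal B_t'$ be the same function of $(\omega,J',x')$. Then (5) also holds for $\mathcal B'_t$, $x'_t$, and the keys that are open under $x'_t$.

Let $S$ be the set of tokens with $J_u=-1$ and $J'_u=1$. Let $Z$ consist of $J,x,J',x'$ and the packets $X_u$ for $u\in S$. Since $K_t$ is part of $\mathcal B_{t+1}$,
$$\sum_tI(K_t;Z\mid\mathcal B_t)\le H(Z)\le(2n+4)T+\mathbb E\sum_{u\in S}\beta_u\log q. \tag{6}$$

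The pair $(\mathcal B_t,Z)$ determines $\mathcal B'_t$, $x_t$, and $x'_t$. Let $h_t$ be the total length of the slots closed under both $x_t$ and $x'_t$. The two versions of (5) give
$$\langle H(K_t\mid\mathcal B_t,Z)\rangle\le\langle h_t\rangle\log q+o(1).$$
Combining this with (4) and (6), we get
$$\mathbb E\sum_t\big(h(x_t)-h_t\big)\le\mathbb E\sum_{u\in S}\beta_u+(O(1/\log q)+o(1))\,T.$$
The left side measures the slots that are closed under $x$ and open under $x'$. Exchange the primed and unprimed variables, and add the two inequalities. ∎

### Removing the Randomness

A *scheme* $f$ maps sign sequences $U\in\{\pm1\}^{2T}$ to report sequences $(f_{t,p}(U))_{t\le T,\,p\in P}$. Its *defect* is $e_1(f)+e_2(f)$, where
$$e_1(f)=\sum_t\max_{\varphi\in\Phi}\mathbb E\,\varphi(f_t(U)),\qquad e_2(f)=\max\ \mathbb E\big[d_{\rm out}(f(U),f(U'))-d_{\rm in}(U,U')\big].$$
Here $U$ is uniform, and the second maximum ranges over all couplings of two uniform variables $U,U'$. Both terms are nonnegative.

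**Lemma 5.7.** *Some scheme has defect at most $(O(1/\log q)+o(1))\,T$.*

*Proof.* Given $\omega$, generate the signs $J_u$ one at a time, coupling each optimally with a fresh fair sign $U_u$. Then generate $x$ given $(\omega,J)$. The sequence $U$ is uniform and independent of $\omega$. By (E3), Cauchy–Schwarz, and Lemma 5.5(1),
$$\mathbb E\,d_{\rm in}(J,U)\le C\sqrt{2T\,(2T-H(J\mid\omega))}\le(O(q^{-1/2})+o(1))\,T. \tag{7}$$

We may write $(J,x)=\xi(U)$, where $\xi$ is a random function that is independent of $U$ given $\omega$. To do so, draw the value of $\xi$ at each point from the corresponding conditional law. Let $f$ be the second component of $\xi$.

Given $(\omega,\xi)$, draw $(U,U')$ from a coupling that attains $e_2(f)$, and put $(J',x')=\xi(U')$. Lemma 5.6, inequality (7), and the triangle inequality give
$$\mathbb Ee_2(f)\le(O(1/\log q)+o(1))\,T.$$

Next let $\xi'$ be a conditionally independent copy of $\xi$, with second component $f'$, and put $(J',x')=\xi'(U)$. The same results give
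$$\mathbb E\,d_{\rm out}(f(U),f'(U))\le(O(1/\log q)+o(1))\,T.$$
Given $(\omega,\xi)$, the sequence $f'(U)$ has the law of $x$ given $\omega$. Since bets are bounded,
$$\mathbb Ee_1(f)\le\sum_t\mathbb E\max_\varphi\mathbb E[\varphi(x_t)\mid\omega]+O\big(\mathbb E\,d_{\rm out}(f(U),f'(U))\big).$$
By Lemma 5.5(2), the expected defect satisfies the required bound. Hence so does the defect of some realisation of $f$. ∎

## 6. From Schemes to Graphs

The remaining argument is combinatorial and does not involve $q$.

**Lemma 6.1.** *If some scheme has defect at most $\varepsilon T$, where $0<\varepsilon\le1/4$, then some graph has value at least $1-O(\sqrt\varepsilon)$.*

*Proof.* Throughout, *few* means $O(\sqrt\varepsilon\,T)$.

*Step 1: reduction to literals.* Put $\alpha_t=\max_\varphi\mathbb E\varphi(f_t(U))$, so that $\sum_t\alpha_t\le\varepsilon T$. For the function $f_{t,p}$ we have $W_0\le\alpha_t$, and hence
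$$W_1+2W_{\ge2}\ge1-\alpha_t+W_{\ge2}.$$

Now let $g$ be the sign of a gate slot in round $t$. Let $\mu$ be the probability that $g=1$ for a slot $\wedge_k$, or that $g=-1$ for a slot $\vee_k$. The bets on positions and edges give $|\mu-1/4|\le3\alpha_t/4$.

We have $1-W_0=4\mu(1-\mu)$. Also, $W_1$ is at most the squared norm of the odd part of $g$, which is $\Pr[g(U)\ne g(-U)]\le2\mu$. Therefore
$$W_1+2W_{\ge2}=2(1-W_0)-W_1\ge6\mu-8\mu^2\ge1-8\alpha_t.$$

Apply the bound on $e_2$ to independent flips of probability $\eta=\sqrt\varepsilon$. The expected input distance is $\eta CT$, so (1) gives
$$\eta\Big(CT-8C\varepsilon T+\sum_{t,p}W_{\ge2}(f_{t,p})\Big)-2\eta^2CT\le\eta CT+\varepsilon T.$$
It follows that $\sum_{t,p}(1-W_1(f_{t,p}))=O(\sqrt\varepsilon\,T)$.

By the Friedgut–Kalai–Naor theorem, we can replace each $f_{t,p}$ by a literal $\pm U_{\pi_p(t)}$, with total disagreement probability $O(\sqrt\varepsilon\,T)$. Bets are bounded and both members of every coupling are uniform, so the new scheme has defect $O(\sqrt\varepsilon\,T)$. From now on $f$ and $\alpha_t$ refer to this new scheme.

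*Step 2: most tokens occur once in each position of their side.* Define the *excess* of a token $u$ as
$$\sum_pc_p\,|\pi_p^{-1}(u)|-(\beta_u-\Gamma).$$
The excesses sum to zero, and each is a multiple of $2^{m+2}>2\Gamma$.

Obtain $U'$ by flipping all tokens of positive excess. Counting position slots only, each of these tokens contributes its excess minus $\Gamma$ to $d_{\rm out}-d_{\rm in}$. This is at least half its excess. So the absolute excesses sum to at most $4e_2(f)$.

Call a token *regular* if its excess is zero. All but few tokens are regular. By Lemma 3.1, a regular token of side $i$ occurs exactly once in each position of $P_i$, and in no other position.

Call a round $t$ *regular* if every token $\pi_p(t)$ is regular. For each $p$, the regular tokens of its side occupy position $p$ in distinct rounds. Hence all but few rounds are regular.

*Step 3: pairings are consistent.* Call a regular token $u$ of side $0$ *sound* if it occurs only in regular rounds. All but few tokens of side $0$ are sound. For a sound token $u$, put $t=\pi_o^{-1}(u)$ and $t_k=\pi_{p_k}^{-1}(u)$.

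Flipping $U_u$ changes one slot for each position in $P_0$. It changes $\wedge_k$ in round $t$ exactly when $f_{t,o_{s_k}}=1$, and $\vee_k$ in round $t_k$ exactly when $f_{t_k,p'_k}=-1$. It changes nothing else. The total length changed is therefore $\beta_u+\Theta_u$, where
$$\Theta_u=\sum_{k=1}^m2^k\,\frac{f_{t,o_{s_k}}-f_{t_k,p'_k}}2 .$$
This is an integer-valued function of mean zero. It depends on at most $2m$ signs, all of side $1$.

Obtain $U'$ by flipping every sound token $u$ with $\Theta_u(U)>0$. The signs of side $1$ are unchanged, so this map is an involution and $U'$ is uniform. Distinct sound tokens affect distinct slots. Hence
$$\sum_{u\text{ sound}}\mathbb E\max(\Theta_u,0)\le e_2(f).$$

Each $\Theta_u$ that is not identically zero contributes at least $4^{-m}$ to this sum. So $\Theta_u$ vanishes identically for all but few sound tokens. Call these tokens *consistent*.

A sum $\sum_k2^kj_k$ with $j_k\in\{-1,0,1\}$ vanishes only if every $j_k$ does. Thus, for a consistent token,
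$$\pi_{o_{s_k}}(t)=\pi_{p'_k}(t_k)\quad\text{for all }k. \tag{8}$$

*Step 4: the graph.* Let $V_i$ be the set of the $T$ tokens of side $i$. For each colour $s$, the pairs $\{\pi_o(t),\pi_{o_s}(t)\}$ with $t$ regular are disjoint. Extend them arbitrarily to a perfect matching.

Call a round $t$ *good* if it is regular, $\alpha_t<1$, and $\pi_p(t)$ is consistent for every $p\in P_0$. Each $\pi_p$ is injective on regular rounds, so all but few rounds are good.

In a good round, (8) says that $\pi_{p_k}(t)$ and $\pi_{p'_k}(t)$ are matched in colour $s_k$, for every $k$. Put $v=\pi_e(t)$. Induction on the length of $w$ gives $\pi_w(t)=v\cdot w$ for every vertex $w$ of the tree.

Let $Q$ be the pattern of $v$. For $w\in L$, the mean of $f_{t,e}f_{t,w}$ is $0$ if $w\notin Q$, and $\pm1$ if $w\in Q$. The value $-1$ is impossible, since the bet $-x_ex_w$ would then give $\alpha_t\ge1$. If $Q\notin\mathcal D$, the bet $\varphi_Q$ would have mean $1$, which is impossible for the same reason. So $Q\in\mathcal D$.

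Distinct good rounds give distinct vertices $v$, and the lemma follows. ∎

## 7. Undecidability

We can now prove the main result.

**Theorem 7.1.** *From a Turing machine one can compute a two-player repeated game $G$, with deterministic public signals and integer payoffs, such that:*

1. *if the machine halts, then $(0,0)\in E(G)$;*
2. *otherwise, for every $T$, every $1$-equilibrium $\sigma$ of the $T$-round game satisfies $\gamma_1^T(\sigma)+\gamma_2^T(\sigma)<-1$.*

*Proof.* Take the test and the gap $\lambda$ of Theorem 2.1. Compute $\varepsilon\in(0,1/4]$ so small that Lemma 6.1 yields a value greater than $1-\lambda$. Compute $q$ so large that the term $O(1/\log q)$ in Lemma 5.7 is at most $\varepsilon/2$. Then compute $\delta$ so small that the term $o(1)$ there is at most $\varepsilon/2$.

If the machine halts, then $(0,0)\in E(G_q)$ by Lemma 4.1. Suppose that it does not halt. A $\delta$-equilibrium of a $T$-round game with total payoff at least $-\delta$ would give, by Lemmas 5.7 and 6.1, a graph of value greater than $1-\lambda$. So there is no such profile.

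Obtain $G$ by multiplying the payoffs of $G_q$ by an integer that is at least $1/\delta$ and clears all denominators. ∎

Part 2 concerns each horizon separately. Our conclusions therefore also hold for the weaker notion of uniform equilibrium payoff in which the profile may depend on the precision.

**Corollary 7.2.** *For two-player games with deterministic public signals and integer payoffs, it is undecidable whether $(0,0)\in E(G)$. Moreover, no algorithm outputs a finite set of rational points within Hausdorff distance $1/5$ of $E(G)$ in the maximum norm.*

*Proof.* In the non-halting case, every point of $E(G)$ has coordinate sum at most $-1$. This gives the first claim. The largest coordinate sum in an approximating set is at least $-2/5$ if the machine halts, and at most $-3/5$ otherwise. This gives the second. ∎

**Corollary 7.3.** *No algorithm produces, from such a game $G$, a dimension $d$ and computable continuous functions $v\colon[0,1]^d\to\mathbb R^2$ and $c\colon[0,1]^d\to\mathbb R$ such that $E(G)=\{v(z):c(z)\le0\}$.*

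*Proof.* Otherwise $(0,0)\notin E(G)$ would be equivalent to the positivity of the computable real number $\min_z\max(c(z),\|v(z)\|)$. Non-halting would then be recursively enumerable. ∎

Since $c$ may be a maximum of several functions, this covers finite systems of non-strict polynomial and entropy inequalities.

## 8. Concluding Remarks and Related Work

Every structure in this paper is bisimilar to a single state. With computation-based strategies, its equilibrium payoffs form the polygon of the folk theorem. With run-based strategies they are easily described at both extremes: we get that polygon if the state records both actions, and the convex hull of the one-shot equilibrium payoffs if it records nothing. Between the extremes they cannot be computed. The failure of invariance found in [GHPW19] can thus be as large as the gap between linear programming and the halting problem.

**Repeated Games with Signals.** Lehrer observed that players can use their signals to generate correlation [Leh91]. He also described two-player uniform equilibrium payoffs in terms of all the finite repetitions of the game [Leh92c]. Our result shows that no effective finite description can replace this one. Entropy methods give formulas for minmax values under particular signalling structures [GT07].

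For strategies that depend only on public signals, Fudenberg and Levine characterise limit perfect equilibrium payoffs by static programs [FL94]. Recall of one's own actions is known to enlarge the equilibrium set [KO06], and our construction relies on such recall.

**Undecidability in Games and Information Theory.** Exact equilibrium questions are undecidable in games with nontrivial state dynamics [UW11, BMS14]. Approximation is undecidable for decision processes with a hidden state [MHC03]. In our games the current state affects neither payoffs nor transitions.

Undecidability results based on entropy include [Li21]. Mestel [Mes22] derived the uncomputability of an entangled channel capacity from $\mathrm{MIP}^*=\mathrm{RE}$ [JNVWY20], the theorem that underlies Theorem 2.1.

**Techniques.** Several of our tools are adapted from elsewhere.

- Private messages are carried by deterministic public announcements in [LS97].
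- The pair of gate keys is Arıkan's polar transform on an erasure channel [Arı09].
- Fourier-analytic rigidity for erasures appears in secure non-interactive simulation [KMN22].
- Identity (3) is the conservation law for directed information [MM05].
- Conditioning on a sparse random sample follows [Mon08], and the coupling behind (7) is Marton's [Mar86].

**Open Questions.** Our gap is computable, but it is tiny relative to the range of the payoffs. We have not excluded approximation to a fixed fraction of that range. The profile of Lemma 4.1 is only an approximate equilibrium at each finite horizon, and we make no claim about exact or sequential equilibria of discounted games. We also do not know whether a single fixed game can have an uncomputable set of equilibrium payoffs.
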